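\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\one}{\ensuremath{(\mathrm{i})}}
\newcommand{\two}{\ensuremath{(\mathrm{ii})}}
\newcommand{\three}{\ensuremath{(\mathrm{iii})}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
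\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\mathbf{R}\!\operatorname{Hom}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\tExt}{\widehat{\operatorname{Ext}}{}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\cyc}{\operatorname{cyc}}
\newcommand{\rank}{\operatorname{rk}}
\newcommand{\ltensor}{\otimes^{\mathbf{L}}}

\title{Gale duality and quiver moduli for maximal modification algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Craw computed the Gale dual of the linearisation map for a noncommutative crepant resolution in dimension three. He predicted that both this result and the Cautis--Logvinenko conjecture extend to maximal modification algebras. We prove both predictions, in any characteristic and with no restriction on the singularities or on the dimension of the fibres. The main step is a singular version of the theorem of Bridgeland--King--Reid and Van den Bergh: every maximal modification algebra of a normal Gorenstein affine threefold is derived equivalent, via the tautological bundle, to a crepant birational model that arises as a component of a quiver moduli space.
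\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The linearisation map and its Gale dual}
Let $\kk$ be an algebraically closed field, and let $R$ be a normal Gorenstein domain of dimension three that is finitely generated over $\kk$. Following Iyama--Wemyss~\cite{IW14a}, a nonzero reflexive $R$-module $M$ is \emph{modifying} if $A:=\End_R(M)$ is a Cohen--Macaulay $R$-module. One calls $A$ a \emph{maximal modification algebra} (MMA) if, in addition, every reflexive module $M'$ for which $M\oplus M'$ is modifying lies in $\add M$. The noncommutative crepant resolutions (NCCRs) of Van den Bergh~\cite{VdB04b} are precisely the MMAs of finite global dimension.

Fix a decomposition $M=\bigoplus_{i\in Q_0}M_i$ into nonzero summands, with idempotents $e_i\in A$. The dimension vector of an $A$-module $N$ is $(\dim_\kk e_iN)_{i\in Q_0}$. Put $v_i:=\rank_R M_i$ and
\[
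\Theta:=\Big\{\theta\in\ZZ^{Q_0} \;\Big\vert\; \sum\nolimits_i\theta_iv_i=0\Big\}.
\]
If $v$ is indivisible and $\theta$ lies in a GIT chamber $C\subseteq\Theta_\QQ$, then the $\theta$-stable $A$-modules of dimension vector $v$ have a fine moduli space $\cM_\theta(A,v)$, with tautological bundle $T=\bigoplus_iT_i$. Exactly one irreducible component $X$ of $\cM_\theta(A,v)$ dominates $\Spec R$. We give it the reduced structure and call it the \emph{main component}. The \emph{linearisation map} is
\[
L_C\colon\Theta\longrightarrow N^1(X),\qquad \eta\longmapsto\bigotimes\nolimits_i\det(T_i)^{\otimes\eta_i},
\]
where $N^1(X)$ is the group of line bundles modulo those of degree zero on every proper curve. When $L_C$ is surjective, its \emph{Gale dual} is the restriction map $G_C\colon\Theta^\vee\to\ker(L_C)^\vee$.

For an NCCR, Craw~\cite[Theorem~1.1]{Craw21} computed $G_C$ from the supports of the objects $\Psi(S_i)$, where the $S_i$ are the vertex simple modules and $\Psi:=T^\vee\ltensor_A(-)$. His proof depends on the theorem of Bridgeland--King--Reid~\cite{BKR01} and Van den Bergh~\cite{VdB04b} that $\Psi$ is an equivalence. In \cite[Section~4.6]{Craw21} he predicts that the result extends to MMAs, and he sketches a conditional version in which one assumes that $\cM_\theta(A,v)$ is birational to $\Spec R$ and that $T$ is tilting. For algebras of infinite global dimension, such statements have been available when the fibres over $\Spec R$ have dimension at most one \cite{VdB04a,Karmazyn17,Wemyss18} (see also \cite{Tomonaga26}), but there $G_C$ is zero. The purpose of this paper is to treat the general case.

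\subsection{The main results}
We first show that finite global dimension is not needed for the derived equivalence.

\begin{theorem}\label{thm:BKR}
Let $A$ be an MMA of $R$ such that $v$ is indivisible, let $\theta\in\Theta_\QQ$ be generic, and let $f\colon X\to\Spec R$ be the main component of $\cM_\theta(A,v)$. Then:
\begin{enumerate}
\item[\one] $X$ is an open and closed subscheme of $\cM_\theta(A,v)$;
\item[\two] $T^\vee$ is a tilting bundle on $X$ and $\End(T\vert_X)\cong A$, so $\Psi\colon D^b(A)\to D^b(X)$ is an equivalence;
\item[\three] $X$ is Gorenstein, and the projective birational morphism $f$ satisfies $\omega_X\cong f^*\omega_R$ and $\RG(\cO_X)=R$. If $\kk$ has characteristic zero and $R$ has canonical singularities, then $X$ is normal with canonical singularities.
\end{enumerate}
\end{theorem}

Indivisibility of $v$ can always be arranged by a Morita equivalence (Corollary~\ref{cor:indivisible}). Thus \emph{every} MMA of $R$ is derived equivalent to a projective crepant birational model of $\Spec R$.

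To describe $G_C$ in terms of the vertex simples, we need them to exist and to account for all numerical classes.

\begin{assumption}\label{ass:num}
For each $i\in Q_0$ there is a one-dimensional $A$-module $S_i$ with $e_iS_i=S_i$. For each finitely generated projective $A$-module $P$, the number $\dim_\kk\Hom_A(P,N)$ depends only on the dimension vector of the finite-dimensional module $N$.
\end{assumption}

This follows from the standing hypothesis \cite[Assumption~3.2]{Craw21} of Craw's paper, under which every $P$ is a sum of modules $Ae_i$. It also holds whenever $A$ is non-negatively graded with $A_0=\bigoplus_i\kk e_i$, since the grading then degenerates $N$ to a sum of the $S_i$.

Let $F_2$ be the Grothendieck group of coherent sheaves on $X$ with proper support, modulo the classes whose Euler pairing with every perfect complex vanishes. Let $F_m\subseteq F_2$ be generated by the sheaves of dimension at most $m$. Write $E_1,\dots,E_g$ for the irreducible proper surfaces in $X$, and $\ell_{E_j}$ for length at the generic point of $E_j$.

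\begin{theorem}\label{thm:Gale}
Let $A$ be an MMA of $R$ satisfying Assumption~\ref{ass:num}. Then $v$ is indivisible. For every chamber $C$ and every $\theta\in C$, we have $\cM_\theta(A,v)=X$, and:
\begin{enumerate}
\item[\one] $F_2/F_0$ is generated by the classes $[\Psi(S_i)]$, subject only to the relation $\sum_iv_i[\Psi(S_i)]=0$;
\item[\two] $F_2/F_1$ is a free abelian group with basis $[\cO_{E_1}],\dots,[\cO_{E_g}]$;
\item[\three] $L_C$ is surjective, and its Gale dual is the projection $G_C\colon F_2/F_0\to F_2/F_1$, given by
\begin{equation}\label{eqn:GC}
G_C\big([\Psi(S_i)]\big)=\sum_{j=1}^g\sum_{k\in\ZZ}(-1)^k\,\ell_{E_j}\big(\cH^k(\Psi(S_i))\big)\,[\cO_{E_j}].
\end{equation}
\end{enumerate}
\end{theorem}

This removes the hypothesis of finite global dimension from \cite[Theorem~1.1]{Craw21}, and both geometric hypotheses from \cite[Proposition~4.8]{Craw21}. Part \two\ is assumed in \cite[Corollary~4.7]{Craw21}. It requires an argument here because $X$ need not be normal.

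\subsection{The Cautis--Logvinenko conjecture}
Suppose now that $v_0=1$ for some $0\in Q_0$. Normalise $T$ so that $T_0=\cO_X$, and let $C_+$ be the chamber containing the cone $\{\theta\mid\theta_i>0\text{ for }i\neq0\}$. For this chamber there is no cancellation in \eqref{eqn:GC}.

\begin{theorem}\label{thm:CL}
Let $A$ be an MMA of $R$ satisfying Assumption~\ref{ass:num} with $v_0=1$, and let $\theta\in C_+$. For each $i\neq0$, exactly one of the following holds:
\begin{enumerate}
\item[$(+)$] $\Psi(S_i)$ is a sheaf of pure dimension two;
\item[$(0)$] $\Psi(S_i)\cong\cO_\ell(-1)$ for a curve $\ell\cong\PP^1$ in $X$;
\item[$(-)$] $\Psi(S_i)[-1]$ is a sheaf of pure dimension two.
\end{enumerate}
The hyperplane $\{\theta_i=0\}$ supports $C_+$ in cases $(+)$ and $(0)$, but not in case $(-)$.
\end{theorem}

In particular, the matrix of $G_{C_+}$ in the bases $\{[\Psi(S_i)]\}_{i\neq0}$ and $\{[\cO_{E_j}]\}$ is \emph{sign-coherent}: no column has entries of both signs. The sign of the $i^{\text{th}}$ column determines which case occurs.

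Cautis and Logvinenko~\cite{CL09} conjectured that $\Psi(S_i)$ is a shifted sheaf when $A$ comes from a finite subgroup of $\operatorname{SL}(3,\CC)$. This was proved for abelian groups in \cite{CL09,CCL17}, and its analogue for dimer models in \cite{BCQ15}. Craw, Lin and Yamagishi~\cite{CLY26} recently obtained the above trichotomy and sign-coherence for all finite subgroups of $\operatorname{SL}(3,\CC)$, leaving aside the version for NCCRs posed in \cite[Conjecture~1.6]{Craw21}. Theorem~\ref{thm:CL} gives both parts of that conjecture in the wider setting of MMAs, where $X$ may be singular and $S_i$ may have infinite projective dimension.

\begin{example}\label{exa:main}
Let $h\in\CC[x,y,z]$ define a smooth plane curve of odd degree $3d$. Let $\mu_3$ act on $S=\CC[x,y,z,w]/(w^2+h)$ with weights $(1,1,1,0)$. Then $A=S\rtimes\mu_3$ is a graded MMA of $R=S^{\mu_3}$ of infinite global dimension (see Section~\ref{sec:example}). For $\theta\in C_+$, the moduli space $X$ is the hypersurface $w^2+t^dh=0$ in $\operatorname{Tot}(\cO_{\PP^2}(-3))\times\mathbb{A}^1$, where $t$ is the fibre coordinate. It contains one proper surface $E\cong\PP^2$. If $d=1$ then $X$ is singular along an elliptic curve in $E$, and if $d\geq3$ then $X$ is not normal. We have $T_i=\cO(i)$ for $i=0,1,2$, and
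\[
\Psi(S_1)=\Omega^1_E(-1)[1],\qquad\Psi(S_2)=\cO_E(-2),\qquad L_{C_+}=\begin{pmatrix}1&2\end{pmatrix},\qquad G_{C_+}=\begin{pmatrix}-2&1\end{pmatrix}.
\]
\end{example}

\begin{remark}
Maximality cannot be dropped. Let $\mu_3$ act on $\CC[x,y,z]$ by scalars, and let $M_0=R$ and $M_1$ be the summands of weights $0$ and $1$. Then $M_0\oplus M_1$ is modifying, and $X=\operatorname{Tot}(\cO_{\PP^2}(-3))$ for $\theta\in C_+$. Here $F_2$ has rank three although there are only two vertices.
\end{remark}

\subsection{The method}
The proofs in \cite{BKR01,VdB04b} apply the intersection theorem to a complex built from finite projective resolutions of the stable modules. Such resolutions do not exist in our setting. Instead we construct a sheaf $\cG$ of rank one on $X$ such that, for $n\gg0$, maximality forces the module $H^0(T\otimes\cG(n))$ to be rigid and of finite projective dimension. This uses the characterisation of MMAs through rigid objects due to Iyama--Wemyss~\cite[Section~2.2]{IW14b}. An argument in the spirit of Mukai's proof that rigid torsion-free sheaves on a K3 surface are locally free~\cite{Mukai87} then shows that $\cG$ is a line bundle. Full faithfulness follows, and we finish with Calabi--Yau duality as in \cite{BKR01}.

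\section{Perfect modules over a maximal modification algebra}
From now on $A=\End_R(M)$ is an MMA. Modules are left modules, and a finitely generated module is \emph{perfect} if it has finite projective dimension. Let $Z\subset\Spec R$ be the locus where $M$ is not locally free, and let $U$ be its complement. Then $Z$ has codimension at least two, so a map of reflexive modules that is an isomorphism over $U$ is an isomorphism. Over $U$, tensoring with $M$ is a Morita equivalence between $R$ and $A$.

\subsection{Duality and Tate cohomology}
Write $\DD=\RHom_R(-,R)$. The trace pairing $A\to\Hom_R(A,R)$ is an isomorphism over $U$, and $A$ is Cohen--Macaulay, so $A\cong\DD A$ as bimodules. Hence $\RHom_A(-,A)\cong\DD$, and $A$ has finite injective dimension on both sides. For $N,N'\in D^b(A)$, adjunction gives $\DD(\DD N\ltensor_AN')\cong\RHom_A(N',N)$. Therefore
\begin{equation}\label{eqn:duality}
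\RHom_A(N,A)\ltensor_AN'\cong\DD\RHom_A(N',N).
\end{equation}
If $N$ is perfect, the left side is $\RHom_A(N,N')$. We write $\tExt^k_A(N,N')$ for Tate cohomology, that is, for the morphisms $N\to N'[k]$ in $D^b(A)$ modulo perfect complexes.

\begin{lemma}\label{lem:duality}
Let $N$ and $N'$ be finitely generated $A$-modules, and put $E=\RHom_A(N,N)$.
\begin{enumerate}
\item[\one] If $N$ is perfect and $\mm\subset R$ is a maximal ideal, then the Matlis dual of $\Ext^k_A(N,N')_\mm$ is $H^{3-k}_\mm(\RHom_A(N',N))$.
\item[\two] Suppose that $\Ext^2_R(H^0(E),R)=0$ and that $H^1(E)$ has no nonzero submodule of finite length. Then there is a morphism $\mu\colon\DD E\to E$ such that $\tExt^1_A(N,N)\cong\operatorname{coker}H^1(\mu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part \one\ is \eqref{eqn:duality} combined with local duality. For \two, the cone of the natural map $\RHom_A(N,A)\ltensor_AN\to E$ computes $\tExt^*_A(N,N)$ by Buchweitz~\cite[Theorem~6.2.5]{Buchweitz}. By \eqref{eqn:duality} we may write this map as $\mu\colon\DD E\to E$, and it suffices to prove that $H^2(\DD E)=0$. Since $R$ has injective dimension three, the only terms that can contribute to this group are $\Ext^2_R(H^0(E),R)$ and $\Ext^3_R(H^1(E),R)$. The first vanishes by hypothesis. The second is dual to the largest finite length submodule of $H^1(E)$, so it vanishes too.
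\end{proof}

Maximality enters only through the next lemma, which is due to Iyama--Wemyss~\cite[Section~2.2]{IW14b}. We recall the short proof.

\begin{lemma}\label{lem:IW}
Let $N$ be a finitely generated $A$-module. If $\tExt^1_A(N,N)$ has no nonzero $R$-submodule of finite length, then $N$ is perfect.
\end{lemma}
\begin{proof}
A third syzygy $K$ of $N$ is maximal Cohen--Macaulay over $R$, and $\Ext^1_A(K,K)\cong\tExt^1_A(N,N)$. An exact sequence $0\to K'\to A^r\to K\to0$ gives
\[
0\to\End_A(K)\to K^r\to\Hom_A(K',K)\to\Ext^1_A(K,K)\to0.
\]
At each maximal ideal the last three terms have depth at least $3$, $2$ and $1$ respectively, so $\End_A(K)$ is maximal Cohen--Macaulay. So is $\Hom_A(K,A)\cong\Hom_R(K,R)$, and hence so is $\End_A(A\oplus K)$. Put $M'=\Hom_A(K,M)$. Checking over $U$, we find that $K\cong\Hom_R(M',M)$ and $\End_R(M\oplus M')\cong\End_A(A\oplus K)^{\mathrm{op}}$. By maximality $M'\in\add M$, so $K$ is projective.
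\end{proof}

\subsection{Modules of rank one}

\begin{proposition}\label{prop:rankone}
Let $N$ be a finitely generated $A$-module, torsion-free over $R$, whose restriction to $U$ is the tensor product of $M\vert_U$ with a line bundle. If $\Hom_A(N,H^1_Z(N))=0$, then $N$ is perfect and $\Ext^1_A(N,N)=0$.
\end{proposition}
\begin{proof}
Put $E=\RHom_A(N,N)$. The unit $R\to E$ is an isomorphism over $U$ and $H^0(E)$ is torsion-free, so $H^0(E)=R$. Since $\RG_Z(E)=\RHom_A(N,\RG_Z(N))$ and $H^0_Z(N)=0$, we have $H^1_Z(E)=\Hom_A(N,H^1_Z(N))=0$. Restriction to $U$ therefore gives an injection
\begin{equation}\label{eqn:injection}
H^1(E)\hookrightarrow H^1(U,\cO_U)=H^2_Z(R).
\end{equation}
As $R$ is Cohen--Macaulay, $H^k_Z(R)=0$ for $k<2$. Hence $H^0_\mm(H^2_Z(R))=H^2_\mm(R)=0$ for every closed point $\mm\in Z$. Thus $H^1(E)$ has no nonzero submodule of finite length, and Lemma~\ref{lem:duality}\two\ applies.

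We claim that $H^1(\mu)=0$. The dual $\DD E\to R$ of the unit is an isomorphism over $U$. By adjunction, every morphism $\DD E\to\RG(U,\cO_U)$ therefore factors through $R$, and so vanishes on $H^1$. Applying this to the composite of $\mu$ with $E\to\RG(U,\cO_U)$ and using \eqref{eqn:injection} proves the claim.

It follows that $\tExt^1_A(N,N)\cong H^1(E)$, so $N$ is perfect by Lemma~\ref{lem:IW}. Its Tate cohomology then vanishes, whence $H^1(E)=0$.
\end{proof}

\begin{corollary}\label{cor:indivisible}
The vector $v$ becomes indivisible after adjoining to $M$ finitely many summands from $\add M$. If Assumption~\ref{ass:num} holds, then $v$ is already indivisible.
\end{corollary}
\begin{proof}
Since $M$ is reflexive, $H^1_Z(M)=0$, so $M$ is a perfect $A$-module. The terms of a finite projective resolution have the form $\Hom_R(M'_k,M)$ with $M'_k\in\add M$. Comparing ranks gives $\sum_k(-1)^k\rank M'_k=1$, which proves the first statement. For a closed point $u\in U$, the fibre $M\otimes\kk(u)$ has dimension vector $v$. Under Assumption~\ref{ass:num}, the Euler form of $A$ therefore satisfies $1=\chi(M,M\otimes\kk(u))=\sum_iv_i\,\chi(M,S_i)$.
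\end{proof}

\section{Maximal modification algebras and quiver moduli}

\subsection{Quiver moduli spaces}
A finite-dimensional $A$-module $N$ with $\theta(N)=0$ is \emph{$\theta$-semistable} if $\theta\geq0$ on its submodules, and \emph{$\theta$-stable} if the inequality is strict on nonzero proper submodules. The parameter $\theta$ is \emph{generic} if these notions agree in dimension vector $v$. Two generic parameters lie in the same chamber if they have the same stable modules of dimension vector $v$.

Let $v$ be indivisible and $\theta$ generic. King~\cite{King94} constructs the fine moduli space $\cM=\cM_\theta(A,v)$, which is projective over the affine quotient of the space of representations. The ring $R$ acts on $T$ by scalars, and this defines $f\colon\cM\to\Spec R$; compare \cite[Section~6.2]{VdB04b}. Since $A$ is finite over $R$, a representation over the fraction field of a discrete valuation ring over $R$ contains an $A$-invariant lattice. The valuative criterion therefore shows that $f$ is proper, and hence projective. By Morita equivalence, $f$ is an isomorphism over $U$, and $T\vert_U$ is the tensor product of $M\vert_U$ with a line bundle. The main component $X$ is the closure of $U$, and we write $\iota\colon U\to X$ for the inclusion.

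Fix a very ample line bundle $\cO(1)$ on $\cM$. The functor $\Psi$ is left adjoint to $\Phi:=\RG(T\otimes-)$. For a closed point $y\in\cM$, let $V_y=\Phi(\cO_y)$ be the corresponding stable module. Then $\End_A(V_y)=\kk$, and $\Hom_A(V_y,V_z)=0$ for $y\neq z$.

We can recover a sheaf from a module of sections, much as in \cite{ACK07}.

\begin{lemma}\label{lem:recover}
Let $\cF$ be a coherent sheaf on $\cM$. For $n\gg0$, the complex $\Phi(\cF(n))$ is a module, and the evaluation map $T^\vee\otimes_A\Phi(\cF(n))\to\cF(n)$ from the underived tensor product is an isomorphism.
\end{lemma}
\begin{proof}
We first treat $\cF=\cO_y$. Since $\Hom(T^\vee\otimes_AV_y,\cO_z)=\Hom_A(V_y,V_z)$, we have $T^\vee\otimes_AV_y\cong\cO_Y$ for a finite subscheme $Y$ supported at $y$. The unit $V_y\to T\otimes\cO_Y$ extends to a map $V_y\otimes_\kk\cO_Y\to T\vert_Y$ of families of $A$-modules. It is nonzero at $y$, so it is an isomorphism. The family over $Y$ is thus constant. As $\cM$ is a fine moduli space, $Y$ is the reduced point.

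Next let $a_1,\dots,a_r$ generate $A$ as a $\kk$-algebra. On $\cM\times\cM$, consider the complex
\begin{equation}\label{eqn:diagonal}
(T^\vee\boxtimes T)^{\oplus r}\xrightarrow{\ \partial\ }T^\vee\boxtimes T\longrightarrow\cO_\Delta\longrightarrow0,
\end{equation}
where $\partial$ has components $a_k\otimes1-1\otimes a_k$ and the second map is evaluation. We have just seen that the surjection $\operatorname{coker}\partial\to\cO_\Delta$ is an isomorphism on each $\cM\times\{y\}$. Since $\cO_\Delta$ is flat over the second factor, Nakayama's lemma shows that \eqref{eqn:diagonal} is exact.

Now tensor \eqref{eqn:diagonal} with $p_2^*\cF(n)$ and push forward along $p_1$, which is a projective morphism followed by an affine one. By Serre vanishing, for $n\gg0$ the result is exact and $\Phi(\cF(n))$ is a module. The cokernel of the first map is then $T^\vee\otimes_A\Phi(\cF(n))$, while the last term is $\cF(n)$.
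\end{proof}

\subsection{A sheaf of rank one on the main component}
So far we know nothing about the singularities of $X$. The following sheaf serves as a substitute for $\cO_X$.

\begin{lemma}\label{lem:G}
There is a coherent sheaf $\cG$ with $\cO_X\subseteq\cG\subseteq\iota_*\cO_U$ such that $\Hom(\cG',\iota_*\cO_U/\cG)=0$ for every subsheaf $\cG'\subseteq\cG$ of finite colength.
\end{lemma}
\begin{proof}
Let $\nu\colon\widetilde X\to X$ be the normalisation, and put $\widetilde\cO=\nu_*\cO_{\widetilde X}\subseteq\iota_*\cO_U$. We claim that $\iota_*\cO_U/\widetilde\cO$ has no nonzero section over the complement of a finite set $\Xi$ of closed points.

Such a section $s$ is given locally by rational functions on $\widetilde X$ that are regular on $U$ and well defined up to regular functions. By normality, $s$ has a pole along some prime divisor, and all its polar divisors lie over $Z$. If one of them dominates a curve in $\Spec R$, let $\Sigma$ be the base change of $\widetilde X$ to the local ring at the generic point of that curve. Otherwise all polar divisors are proper, and we let $\Sigma$ be a general hyperplane section of $\widetilde X$. In both cases $\Sigma$ is a normal surface that avoids $\nu^{-1}(\Xi)$ and is projective and birational over an affine surface. Moreover, $s\vert_\Sigma$ has poles, and they all lie on curves that are contracted to points.

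Choose a resolution of $\Sigma$ on which the fractional ideal $\cO+\cO s$ becomes invertible, say equal to $\cO(D)$. Then $D$ is nonzero, effective and supported on contracted curves. Since $s$ generates $\cO(D)/\cO$, we have $\cO_D(D)\cong\cO_D$, so $D^2=0$. This contradicts the negative definiteness of the intersection form on contracted curves \cite[Lemma~14.1]{Lipman69}, and the claim follows.

Let $\mathcal T$ be the class of coherent sheaves on $X$ that have a finite filtration whose factors are quotients of ideals of finite colength in $\cO_X$. It is closed under quotients, extensions and passage to subsheaves of finite colength. By the claim, any map from an ideal of finite colength to $\iota_*\cO_U/\widetilde\cO$ has image of finite length, and this image is zero by normality. Hence $\Hom(\mathcal T,\iota_*\cO_U/\widetilde\cO)=0$.

Since $\widetilde\cO$ is coherent, we may choose $\cG\in\mathcal T$ maximal subject to $\cO_X\subseteq\cG\subseteq\widetilde\cO$. Maximality gives $\Hom(\mathcal T,\widetilde\cO/\cG)=0$. Thus $\Hom(\mathcal T,\iota_*\cO_U/\cG)=0$, and every $\cG'$ lies in $\mathcal T$.
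\end{proof}

\subsection{The derived equivalence}

\begin{proof}[Proof of Theorem~\ref{thm:BKR}]
Take $\cG$ from Lemma~\ref{lem:G}, put $\cI=\iota_*\cO_U/\cG$, and regard both as sheaves on $\cM$. Fix a closed point $y\in X$, and let $\cG'$ be the kernel of a surjection $\cG\to\cO_y$. Let $n$ be large enough that Lemma~\ref{lem:recover} holds for $\cG$ and $\cG'$. Then $N=\Phi(\cG(n))$ and $N'=\Phi(\cG'(n))$ fit into an exact sequence
\begin{equation}\label{eqn:NN}
0\longrightarrow N'\longrightarrow N\longrightarrow V_y\longrightarrow0.
\end{equation}

\smallskip
\noindent\textsc{Step 1: $N$ is perfect and rigid.} The module $N$ is torsion-free, and over $U$ it is the tensor product of $M$ with a line bundle. Moreover, $H^1_Z(N)=\Gamma(U,N)/N$ embeds in $H^0(T\otimes\cI(n))$. For any $A$-module $B$, adjunction therefore embeds $\Hom_A(B,H^1_Z(N))$ in $\Hom(T^\vee\otimes_AB,\cI(n))$. Lemmas~\ref{lem:recover} and \ref{lem:G}, together with the surjection in \eqref{eqn:NN}, give
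\begin{equation}\label{eqn:vanishing}
\Hom_A(B,H^1_Z(N))=0\quad\text{for }B\in\{N,N',V_y\}.
\end{equation}
By Proposition~\ref{prop:rankone}, $N$ is perfect and $\Ext^1_A(N,N)=0$.

\smallskip
\noindent\textsc{Step 2: $\Psi(N)$ is locally free near $y$.} For every maximal ideal $\mm\subset R$ we have $H^0_\mm(N)=0$ and $H^1_\mm(N)\subseteq H^1_Z(N)$; here $H^1_\mm(N)=0$ if $\mm\in U$. Thus \eqref{eqn:vanishing} implies that $H^k_\mm(\RHom_A(B,N))=0$ for $k\leq1$ and $B\in\{N',V_y\}$. By Lemma~\ref{lem:duality}\one,
\[
\Ext^k_A(N,N')=\Ext^k_A(N,V_y)=0\quad\text{for }k\geq2.
\]
The exact sequence $\Ext^1_A(N,N)\to\Ext^1_A(N,V_y)\to\Ext^2_A(N,N')$ now shows that $\Ext^1_A(N,V_y)=0$. Hence $\RHom(\Psi(N),\cO_y)=\RHom_A(N,V_y)$ is concentrated in degree zero, so the perfect complex $\Psi(N)$ is a locally free $\cO_\cM$-module near $y$. By Lemma~\ref{lem:recover}, the counit $\Psi\Phi(\cG(n))\to\cG(n)$ is an isomorphism near $y$.

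In particular, $\cG$ is a nonzero locally free $\cO_\cM$-module near $y$. It is annihilated by the ideal of $X$, so $X=\cM$ as schemes near $y$. As $y$ was arbitrary, this proves \one\ and shows that $\cG$ is a line bundle on $X$. From now on we restrict $T$, $\Phi$ and $\Psi$ to $X$.

\smallskip
\noindent\textsc{Step 3: $\Phi$ is fully faithful on perfect complexes.} For fixed $y$, consider the perfect complexes $\cF$ on $X$ such that $\Phi(\cF)$ is perfect and $\Psi\Phi(\cF)\to\cF$ is an isomorphism at $y$. They form a thick subcategory, and by Steps 1 and 2 it contains $\cG(n)$ for all large $n$. Any four consecutive twists of a line bundle by $\cO(1)$ generate the perfect complexes on a quasi-projective threefold \cite[Theorem~4]{Orlov09}. Letting $y$ vary, we see that $\Phi$ preserves perfect complexes and that the counit is an isomorphism on all of them.

\smallskip
\noindent\textsc{Step 4: $T^\vee$ is tilting.} Complete the unit to a triangle
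\[
A\longrightarrow\Phi(T^\vee)\longrightarrow K\longrightarrow A[1].
\]
By Step 3, $K$ is perfect and $\Psi(K)=0$. Adjunction gives $\RHom_A(K,\Phi(T^\vee))=0$, and then \eqref{eqn:duality} gives $\RHom_A(\Phi(T^\vee),K)=0$. The second map of the triangle is therefore zero, so $K[-1]$ is a summand of $A$. But $K$ is supported on $Z$ and $A$ is torsion-free, so $K=0$. Thus $\RHom(T,T)=A$.

Every perfect complex $\cF\cong\Psi\Phi(\cF)$ lies in the thick subcategory generated by $\Psi(A)=T^\vee$, so $T^\vee$ is tilting. Since $X$ is projective over $\Spec R$, the functors $\Phi$ and $\Psi$ are inverse equivalences between $D^b(X)$ and $D^b(A)$ by \cite[Theorem~7.6]{HVdB07}. This proves \two.

\smallskip
\noindent\textsc{Step 5: crepancy.} As $v$ is indivisible, some $v_i$ is invertible in $\kk$, so $\cO_X$ is a summand of $T\otimes T^\vee$. Since $R$ is normal, it follows that $\RG(\cO_X)=R$. Grothendieck duality turns this equality into a morphism $\tau\colon\cO_X\to f^!R$ that is an isomorphism over $U$. Applying $\Phi(T^\vee\otimes-)$ gives a map $A\to\DD A$ of reflexive modules, which is an isomorphism because it is one over $U$. Hence $\tau$ is an isomorphism. Thus $X$ is Gorenstein and $\omega_X\cong f^*\omega_R$.

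Finally, suppose that $R$ has canonical singularities in characteristic zero, and let $\pi\colon X'\to X$ be a resolution. Then $\pi^*\omega_X=(f\pi)^*\omega_R\subseteq\omega_{X'}$, so $\pi_*\cO_{X'}\otimes\omega_X\subseteq\pi_*\omega_{X'}\subseteq\omega_X$. Hence $X$ is normal, and the inclusion $\pi^*\omega_X\subseteq\omega_{X'}$ says that its singularities are canonical.
\end{proof}

\subsection{Images of finite-dimensional modules}
The equivalence $\Psi$ is $R$-linear, so it identifies complexes with finite-dimensional cohomology and complexes with proper support. Since $X$ is an integral threefold, the fibres of $f\colon X\to\Spec R$ have dimension at most two, and only finitely many have dimension two. Let $W$ be the union of the latter.

\begin{lemma}\label{lem:H2}
Let $\cF$ be a coherent sheaf on $X$ and let $\Xi\subset X$ be a finite set of closed points. Then $H^2(T\otimes\cF)$ is a quotient of a module that has a finite filtration with factors $V_z$, $z\in W\setminus\Xi$.
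\end{lemma}
\begin{proof}
The module $H^2(T\otimes\cF)$ is annihilated by an ideal $\mathfrak a\subseteq R$ with zero set $f(W)$. As $H^2$ is right exact, we may replace $\cF$ by $\cF/\mathfrak a\cF$, which is supported on $W$. Two general hyperplanes cut $W$ in a finite set $\Delta$ disjoint from $\Xi$, and $W\setminus\Delta$ is a union of two affine open sets. Hence $H^2_\Delta(T\otimes\cF)\to H^2(T\otimes\cF)$ is surjective. The source is $\bigoplus_{z\in\Delta}T\otimes H^2_z(\cF)$. Each $H^2_z(\cF)$ is a union of $\cO_{X,z}$-modules of finite length, and the target is finite-dimensional, so the result follows.
\end{proof}

\begin{lemma}\label{lem:amplitude}
Let $N$ be a finite-dimensional $A$-module. Then:
\begin{enumerate}
\item[\one] $\cH^k(\Psi(N))=0$ unless $-2\leq k\leq0$;
\item[\two] a closed point $y$ lies in the support of $\cH^0(\Psi(N))$ if and only if $\Hom_A(N,V_y)\neq0$;
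\item[\three] if $\theta\geq0$ on every submodule of $N$, then $\cH^{-2}(\Psi(N))=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The upper bound in \one\ is clear, and \two\ is adjunction. Let $k$ be the lowest degree in which $\Psi(N)$ has cohomology. Some line bundle $\cF$ admits a nonzero map to $\cH^k(\Psi(N))$, so
\[
0\neq\Hom(\cF,\Psi(N)[k])=\Hom(\Phi(\cF),N[k]).
\]
Since $\Phi(\cF)$ has cohomology in degrees at most two, $k\geq-2$. If $k=-2$, there is a map $H^2(T\otimes\cF)\to N$ with nonzero image $N_1$. By Lemma~\ref{lem:H2}, $N_1$ is a quotient of a semistable module with stable factors $V_z$, $z\notin\Xi$, so $\theta(N_1)\leq0$. Under the hypothesis of \three\ we get $\theta(N_1)=0$. Then $N_1$ is itself semistable, and each of its stable factors is some $V_z$ with $z\notin\Xi$. This cannot hold for every $\Xi$.
\end{proof}

\section{Gale duality for the linearisation map}

\subsection{Proper surfaces in the moduli space}
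For $\cF\in D^b(X)$ with proper support, define the cycle
\[
\cyc(\cF)=\sum_{j=1}^g\sum_{k\in\ZZ}(-1)^k\ell_{E_j}\big(\cH^k(\cF)\big)\,E_j.
\]
This is additive on triangles. By d\'evissage, if $\cyc(\cF)=\sum_j a_jE_j$ then
\begin{equation}\label{eqn:devissage}
[\cF]\equiv\sum\nolimits_ja_j[\cO_{E_j}]\pmod{F_1};
\end{equation}
see \cite[Proposition~2.1]{Craw21}. To prove that the classes $[\cO_{E_j}]$ are independent we need enough Cartier divisors, and here we use maximality a second time.

\begin{proposition}\label{prop:QCartier}
For each $j$, a positive multiple of $E_j$ is the cycle of a Cartier divisor with proper support.
\end{proposition}
\begin{proof}
Let $\cF$ be a perfect complex with proper support. Its determinant is canonically trivial away from the support, and this defines a Cartier divisor \cite{KM76}. The cycle of this divisor is $\cyc(\cF)$. Indeed, over a one-dimensional local domain, the Grothendieck group of perfect complexes with finite length cohomology is generated by Koszul complexes on one element, and for these the assertion is the definition of the order of vanishing.

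Since $\cO_{E_j}\cong\Psi\Phi(\cO_{E_j})$, the cycle $E_j$ is an integer combination of cycles $\cyc\Psi(S)$ with $S$ simple. It is therefore enough to show, for each simple module $S$, that either $\cyc\Psi(S)=0$ or some nonzero perfect module of finite length has $S$ as its only composition factor.

Let $\widehat R$ and $\widehat A$ be the completions at the maximal ideal $\mm$ that annihilates $S$. Choose an idempotent $e\in\widehat A$ that acts as zero on $S$ and as the identity on the other simple $\widehat A$-modules. Put $J=\widehat Ae\widehat A$ and $B=\widehat A/J$. Then $S$ is the only simple $B$-module.

Suppose first that $B$ has finite length. Since $\Hom_{\widehat A}(J,B)=0$, we have $\Ext^1_A(B,B)=0$. Also $\Ext^2_R(\End_A(B),R)=0$, because $\End_A(B)$ has finite length. Lemmas~\ref{lem:duality}\two\ and \ref{lem:IW} show that $B$ is perfect.

Otherwise, choose a prime $\mathfrak p\subset\widehat R$ in the support of $B$ with $\dim\widehat R/\mathfrak p=1$. Let $B'$ be the quotient of $B/\mathfrak pB$ by its largest submodule of finite length. Any $r\in\mm\setminus\mathfrak p$ acts injectively on $B'$, and $B'/rB'$ is a nonzero module of finite length whose composition factors are copies of $S$.

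The bundle $T^\vee$ remains tilting on $\widehat X=X\times_R\widehat R$, so $\Psi(B')$ is a bounded coherent complex on $\widehat X$ whose cohomology is annihilated by $\mathfrak p$. The local ring of $\widehat X$ at the generic point of any $E_j$ over $\mm$ has dimension one, and by flatness it embeds in the fraction field of the normal domain $\widehat R$. The cohomology of $\Psi(B')$ therefore has finite length at that point. As $\Psi(B'/rB')$ is the cone of an endomorphism of $\Psi(B')$, its cycle is zero. Hence $\cyc\Psi(S)=0$.
\end{proof}

\begin{corollary}\label{cor:basis}
The classes $[\cO_{E_1}],\dots,[\cO_{E_g}]$ form a $\ZZ$-basis of $F_2/F_1$.
\end{corollary}
\begin{proof}
They generate by \eqref{eqn:devissage}. Suppose that $\alpha=\sum_ja_j[\cO_{E_j}]$ lies in $F_1$, with the $a_j$ not all zero. After passing to a multiple, we may assume that $\sum_ja_jE_j$ is the cycle $[D]$ of a Cartier divisor $D$ with proper support. Choose a divisor $H$ on $X$ whose pullback to the normalisation $\widetilde X$ is very ample. The Euler pairing with $(1-[\cO(H)])(1-[\cO(D)])$ vanishes on $F_1$, and its value on $\alpha$ is $H\cdot D\cdot[D]$. By the projection formula, this number is the self-intersection of the pullback of $D$ to a general hyperplane section of $\widetilde X$. That pullback is a nonzero divisor supported on contracted curves of a normal surface, so its self-intersection is negative. This is a contradiction.
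\end{proof}

\subsection{The Gale dual map}
We can now follow the duality argument of \cite{Craw21}. The proof that $\cM=X$ is modelled on \cite[Section~8]{BKR01}.

\begin{proof}[Proof of Theorem~\ref{thm:Gale}]
The vector $v$ is indivisible by Corollary~\ref{cor:indivisible}, so Theorem~\ref{thm:BKR} applies. The equivalence $\Phi$ identifies the perfect complexes on the two sides and preserves Euler pairings. Assumption~\ref{ass:num} therefore says that
\begin{equation}\label{eqn:F2}
F_2\longrightarrow\ZZ^{Q_0},\qquad[\cF]\longmapsto\big(\chi(T_i\otimes\cF)\big)_{i\in Q_0}
\end{equation}
is an isomorphism. It sends the classes $[\Psi(S_i)]$ to the standard basis, and each $[\cO_y]$ to $v$. This proves \one\ and identifies the free group $F_2/F_0$ with $\Theta^\vee$. Part \two\ is Corollary~\ref{cor:basis}.

Suppose that a stable module $N$ of dimension vector $v$ defines a point outside $X$. By Lemma~\ref{lem:amplitude}, $\Psi(N)=\cF[1]$ for a sheaf $\cF$. By \eqref{eqn:F2}, we have $[\cF]=-[\cO_y]$, so $\cF$ has Hilbert polynomial $-1$. This is absurd, so $\cM=X$.

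For an irreducible proper curve $\ell$ and $\eta\in\Theta$, Riemann--Roch gives
\begin{equation}\label{eqn:curve}
\eta([\cO_\ell])=\sum\nolimits_i\eta_i\,\chi(T_i\vert_\ell)=\sum\nolimits_i\eta_i\deg(T_i\vert_\ell)=L_C(\eta)\cdot\ell.
\end{equation}
Given a line bundle $\mathcal L$, the function $[\cF]\mapsto\chi(\mathcal L\otimes\cF)-\chi(\cF)$ is an integral linear form on $F_2/F_0$, so it is an element $\eta\in\Theta$. Then $L_C(\eta)=[\mathcal L]$ by \eqref{eqn:curve}, so $L_C$ is surjective. The same formula shows that $\ker(L_C)$ is the annihilator $(F_2/F_1)^\vee$ of $F_1/F_0$. Since $F_2/F_1$ is free, the dual of the inclusion $\ker(L_C)\subseteq\Theta$ is the projection $F_2/F_0\to F_2/F_1$. Formula \eqref{eqn:GC} is now \eqref{eqn:devissage}.
\end{proof}

\subsection{Maximality in the example}\label{sec:example}
We explain why the algebra $A=S\rtimes\mu_3$ of Example~\ref{exa:main} is an MMA. Nothing else depends on this. The action is free away from the origin, so $A=\End_R(S)$, and $A$ is Cohen--Macaulay with an isolated singularity. By \cite[Section~2.2]{IW14b}, it suffices to show that a maximal Cohen--Macaulay $A$-module $K$ with $\Ext^1_A(K,K)=0$ is projective. This will follow if
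\[
\dim\tExt^0_A(K,K)-\dim\tExt^1_A(K,K)=0.
\]
The Riemann--Roch formula for equivariant matrix factorisations \cite[Section~4.2]{PV12} writes the left side as a sum of contributions from the elements of $\mu_3$. A nontrivial element contributes zero, because its fixed subspace in $\CC^4$ has odd dimension. The identity contributes a multiple of a value of Hochster's theta pairing on $S$. This pairing vanishes on a factorial isolated hypersurface singularity of dimension three \cite{Dao10,DK14}, and $S$ is factorial because $h$ is irreducible of odd degree \cite{Samuel64}.

\section{The Cautis--Logvinenko conjecture}
In this section Assumption~\ref{ass:num} holds. We use \eqref{eqn:F2} to evaluate elements of $\Theta_\QQ$ on sheaves with proper support.

\subsection{Stability and cohomology sheaves}
The following inequalities hold in every chamber.

\begin{lemma}\label{lem:tilt}
Let $\theta\in C$, and let $N$ be a finite-dimensional $A$-module with $\theta\geq0$ on all of its submodules. Then $\theta\geq0$ on every quotient of $\cH^0(\Psi(N))$, and $\theta\leq0$ on every subsheaf of $\cH^{-1}(\Psi(N))$.
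\end{lemma}
\begin{proof}
Among finite-dimensional modules, let $\mathcal X$ consist of those with $\theta<0$ on every nonzero quotient, and $\mathcal Y$ of those with $\theta\geq0$ on every submodule. Then $(\mathcal X,\mathcal Y)$ is a torsion pair; the torsion part of a module is the smallest submodule on which $\theta$ is minimal. Let $\mathcal B$ be the tilted heart, whose objects have $H^0\in\mathcal Y$, $H^1\in\mathcal X$ and no other cohomology. Then $\theta\geq0$ on $\mathcal B$, and $N\in\mathcal B$.

Each $V_y$ lies in $\mathcal Y$. Lemma~\ref{lem:amplitude} therefore shows that $\Psi(\mathcal X)$ has cohomology in degrees $-2,-1$ and that $\Psi(\mathcal Y)$ has cohomology in degrees $-1,0$. Hence $\Psi(\mathcal B)$ has cohomology in degrees $-1,0$. A bounded heart with this property is the tilt of the standard heart at a torsion pair $(\mathcal X',\mathcal Y')$ of sheaves with proper support \cite[Lemma~1.1.2]{Polishchuk07}. Thus $\cH^0(\Psi(N))\in\mathcal X'$ and $\cH^{-1}(\Psi(N))\in\mathcal Y'$, where $\mathcal X'$ and $\mathcal Y'[1]$ lie in $\Psi(\mathcal B)$. It remains to note that $\mathcal X'$ is closed under quotients and $\mathcal Y'$ under subsheaves.
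\end{proof}

\subsection{The trichotomy}
Now let $v_0=1$ and $C=C_+$. A module of dimension vector $v$ is stable precisely when it is generated by its component at vertex $0$. Hence there is a tautological surjection $Ae_0\otimes\cO_X\to T$, and each $T_j$ is globally generated. The classes $s_j=[\Psi(S_j)]$ for $j\neq0$ form a basis of $F_2/F_0$. Below, all classes are taken in $F_2/F_0$, and a class is \emph{non-negative} if its coefficients in this basis are. We use three observations.
\begin{enumerate}
\item[(a)] A sheaf with proper support has class zero if and only if it has finite length. This is clear from its Hilbert polynomial.
\item[(b)] By \eqref{eqn:curve}, an irreducible proper curve has non-negative class $[\cO_\ell]=\sum_{j\neq0}\deg(T_j\vert_\ell)\,s_j$.
\item[(c)] Let $N$ be finite-dimensional with $e_0N=0$. Then $\Psi(N)$ has cohomology only in degrees $-1,0$. Quotients of $\cH^0(\Psi(N))$ have non-negative class, and subsheaves of $\cH^{-1}(\Psi(N))$ have non-positive class. Indeed, Lemmas~\ref{lem:amplitude} and \ref{lem:tilt} apply to every $\theta$ with $\theta_j>0$ for all $j\neq0$.
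\end{enumerate}

\begin{proposition}\label{prop:pure}
Let $i\neq0$, and let $N$ be a nonzero finite-dimensional module with $N=e_iN$. Then $\Psi(N)$ is either a sheaf, or of the form $\cF[1]$ for a sheaf $\cF$ of pure dimension two. Which alternative holds depends only on $i$.
\end{proposition}
\begin{proof}
Write $\cH^k=\cH^k(\Psi(N))$ and suppose that $\cH^{-1}\neq0$. Since $H^0(T\otimes\cH^{-1})=H^{-1}(N)=0$, the sheaf $\cH^{-1}$ has no nonzero subsheaf of finite length. By (a), (b) and (c), it has no subsheaf of dimension one. Thus it is pure of dimension two.

The non-negative classes $[\cH^0]$ and $-[\cH^{-1}]$ add up to a multiple of $s_i$, so each is a multiple of $s_i$. The second is nonzero by (a). It follows that
\begin{equation}\label{eqn:star}
\text{every sheaf whose class is a non-negative multiple of $s_i$ has finite length,}
\end{equation}
because a suitable direct sum of copies of such a sheaf and of $\cH^{-1}$ has class zero. In particular, $\cH^0$ has finite length.

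Suppose that $\cH^0\neq0$, and choose a surjection $\cH^0\to\cO_y$. It induces a surjection $H^0(T\otimes\cH^0)\to V_y$. Applying $\Phi$ to the triangle $\cH^{-1}[1]\to\Psi(N)\to\cH^0$ gives an exact sequence
\[
N\longrightarrow H^0(T\otimes\cH^0)\longrightarrow H^2(T\otimes\cH^{-1})\longrightarrow0.
\]
Hence the cokernel $\overline V$ of $N\to V_y$ is a quotient of $H^2(T\otimes\cH^{-1})$, and $e_j\overline V=e_jV_y$ for all $j\neq i$. In particular $\overline V\neq0$. By Lemma~\ref{lem:H2}, there is a nonzero map $V_z\to\overline V$ for infinitely many $z\in W$. Both modules are generated by their one-dimensional components at vertex $0$, so after rescaling, such a map is a surjection of quotients of $Ae_0$ (compare \cite[Lemma~4.2]{CLY26}). Counting dimensions, we see that $e_jV_z=e_jV_y$ as quotients of $e_jAe_0$ for all $j\neq i$.

This last condition on $z$ is closed. As it holds at infinitely many points of $W$, it holds along an irreducible proper curve $\ell$. Then $T_j\vert_\ell$ is trivial for $j\neq i$, so $[\cO_\ell]$ is a non-negative multiple of $s_i$ by (b). This contradicts \eqref{eqn:star}, so $\cH^0=0$.

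Finally, if the second alternative holds for one module, then \eqref{eqn:star} and (a) show that no sheaf has class a positive multiple of $s_i$. The first alternative then holds for no module.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CL}]
By Proposition~\ref{prop:pure}, either $(-)$ holds or $\cF=\Psi(S_i)$ is a sheaf. Assume the latter. Since $\RG(\cF)=e_0S_i=0$, the sheaf $\cF$ has no nonzero subsheaf of finite length. Let $\cF'$ be its largest subsheaf of dimension at most one. The classes $[\cF']$ and $[\cF/\cF']$ are non-negative by (b) and (c). Their sum is the basis element $s_i$, so one of them is zero. By (a), either $\cF'=0$, which is case $(+)$, or $\cF=\cF'$.

If $\cF=\cF'$, then $s_i$ is the sum of the nonzero, non-negative classes of the curves in the support of $\cF$, counted with multiplicity. Hence $\cF$ is a torsion-free sheaf of rank one on a single integral curve $\ell$, and $[\cO_\ell]=s_i$. By (b), the globally generated line bundle $\det(T_i)$ has degree one on $\ell$. It defines a finite birational map $\ell\to\PP^1$, so $\ell\cong\PP^1$. As $\RG(\cF)=0$, we have $\cF\cong\cO_\ell(-1)$. This is case $(0)$.

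In cases $(+)$ and $(0)$, Lemma~\ref{lem:amplitude}\two\ shows that $S_i$ is a submodule of some $V_y$, so $\theta_i>0$ throughout $C_+$. Since $C_+$ contains the cone $\{\theta_j>0\text{ for }j\neq0\}$, the hyperplane $\{\theta_i=0\}$ supports a facet of $C_+$.

In case $(-)$, Proposition~\ref{prop:pure} and Lemma~\ref{lem:amplitude}\two\ show that no $V_y$ has a nonzero submodule $N$ with $N=e_iN$. Every nonzero proper submodule $N\subset V_y$ therefore has $e_0N=0$ and $e_jN\neq0$ for some $j\neq0,i$. Choose a generic $\theta'$ with $-1/v_i<\theta'_i<0$ and $\theta'_j>1$ for $j\neq0,i$. Then every $V_y$ is $\theta'$-stable. The resulting morphism $X\to\cM_{\theta'}(A,v)$ is proper and is an isomorphism over $U$. Its target is irreducible by Theorem~\ref{thm:Gale}, so it is surjective. Thus $\theta$ and $\theta'$ have the same stable modules, that is, $\theta'\in C_+$. Hence $\theta_i$ takes both signs on $C_+$.
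\end{proof}

Transposing the matrix of $G_{C_+}$ gives Reid's recipe, in the sense of \cite[Section~6]{Craw21}, for an MMA.

\begin{corollary}
In the situation of Theorem~\ref{thm:CL}, let $m_{ij}$ be the length at the generic point of $E_j$ of the unique nonzero cohomology sheaf of $\Psi(S_i)$. The relations
\[
\bigotimes_{i\text{ of type }(+)}\det(T_i)^{\otimes m_{ij}}\;\equiv\bigotimes_{i\text{ of type }(-)}\det(T_i)^{\otimes m_{ij}}\qquad(1\leq j\leq g)
\]
form a $\ZZ$-basis of the lattice of numerical relations between the line bundles $\det(T_i)$, $i\neq0$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:Gale}, the rows of the matrix of $G_{C_+}$ form a basis of $\ker(L_{C_+})$. Theorem~\ref{thm:CL} gives the signs of their entries.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACK07} L.~\'Alvarez-C\'onsul and A.~King, \emph{A functorial construction of moduli of sheaves}, Invent. Math. \textbf{168} (2007).

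\bibitem{BCQ15} R.~Bocklandt, A.~Craw and A.~Quintero V\'elez, \emph{Geometric Reid's recipe for dimer models}, Math. Ann. \textbf{361} (2015).

\bibitem{BKR01} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{Buchweitz} R.-O.~Buchweitz, \emph{Maximal Cohen--Macaulay modules and Tate cohomology}, Math. Surveys Monogr. \textbf{262}, Amer. Math. Soc., 2021.

\bibitem{CCL17} S.~Cautis, A.~Craw and T.~Logvinenko, \emph{Derived Reid's recipe for abelian subgroups of $\operatorname{SL}_3(\CC)$}, J. Reine Angew. Math. \textbf{727} (2017).

\bibitem{CL09} S.~Cautis and T.~Logvinenko, \emph{A derived approach to geometric McKay correspondence in dimension three}, J. Reine Angew. Math. \textbf{636} (2009).

\bibitem{Craw21} A.~Craw, \emph{Gale duality and the linearisation map for noncommutative crepant resolutions}, arXiv:2109.09565.

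\bibitem{CLY26} A.~Craw, H.-Y.~Lin and R.~Yamagishi, \emph{The Cautis--Logvinenko conjecture}, arXiv:2607.25982.

\bibitem{Dao10} H.~Dao, \emph{Remarks on non-commutative crepant resolutions of complete intersections}, Adv. Math. \textbf{224} (2010).

\bibitem{DK14} H.~Dao and K.~Kurano, \emph{Hochster's theta pairing and numerical equivalence}, J. K-Theory \textbf{14} (2014).

\bibitem{HVdB07} L.~Hille and M.~Van den Bergh, \emph{Fourier--Mukai transforms}, in: Handbook of tilting theory, Cambridge Univ. Press, 2007.

\bibitem{IW14a} O.~Iyama and M.~Wemyss, \emph{Maximal modifications and Auslander--Reiten duality for non-isolated singularities}, Invent. Math. \textbf{197} (2014).

\bibitem{IW14b} O.~Iyama and M.~Wemyss, \emph{Singular derived categories of $\QQ$-factorial terminalizations and maximal modification algebras}, Adv. Math. \textbf{261} (2014).

\bibitem{Karmazyn17} J.~Karmazyn, \emph{Quiver GIT for varieties with tilting bundles}, Manuscripta Math. \textbf{154} (2017).

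\bibitem{King94} A.~King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. Oxford \textbf{45} (1994).

\bibitem{KM76} F.~Knudsen and D.~Mumford, \emph{The projectivity of the moduli space of stable curves I: preliminaries on ``det'' and ``Div''}, Math. Scand. \textbf{39} (1976).

\bibitem{Lipman69} J.~Lipman, \emph{Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES \textbf{36} (1969).

\bibitem{Mukai87} S.~Mukai, \emph{On the moduli space of bundles on K3 surfaces I}, in: Vector bundles on algebraic varieties (Bombay, 1984), Tata Inst. Fund. Res., 1987.

\bibitem{Orlov09} D.~Orlov, \emph{Remarks on generators and dimensions of triangulated categories}, Mosc. Math. J. \textbf{9} (2009).

\bibitem{Polishchuk07} A.~Polishchuk, \emph{Constant families of t-structures on derived categories of coherent sheaves}, Mosc. Math. J. \textbf{7} (2007).

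\bibitem{PV12} A.~Polishchuk and A.~Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. \textbf{161} (2012).

\bibitem{Samuel64} P.~Samuel, \emph{Lectures on unique factorization domains}, Tata Inst. Fund. Res., 1964.

\bibitem{Tomonaga26} R.~Tomonaga, \emph{Tilting bundles and modifying modules in relative dimension one}, arXiv:2611.07987.

\bibitem{VdB04a} M.~Van den Bergh, \emph{Three-dimensional flops and noncommutative rings}, Duke Math. J. \textbf{122} (2004).

\bibitem{VdB04b} M.~Van den Bergh, \emph{Non-commutative crepant resolutions}, in: The legacy of Niels Henrik Abel, Springer, 2004.

\bibitem{Wemyss18} M.~Wemyss, \emph{Flops and clusters in the homological minimal model programme}, Invent. Math. \textbf{211} (2018).

\end{thebibliography}

\end{document}
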